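\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A basis of compactly supported eigenfunctions]{Cutting off eigenfunctions, and a uniformly elliptic operator with a basis of compactly supported eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq3$ we construct a uniformly elliptic operator $-\dv(A\nabla)$ on $\R^n$ for which $L^2(\R^n)$ has an orthonormal basis of compactly supported eigenfunctions. The coefficients are locally H\"older continuous of every order less than one, and may be prescribed on any ball. With Lipschitz coefficients, or in the plane, there can be no such eigenfunction at all. The main step is a procedure that cuts off one eigenfunction in a spectral gap while hardly disturbing finitely many others. As a consequence, for a dense set of initial data the heat, wave and Schr\"odinger evolutions remain in a fixed compact set for all time.
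\end{abstract}

\maketitle

\section{Introduction}

Eigenfunctions that vanish outside a bounded set are a familiar feature of analysis on fractals. They exist on the Sierpinski gasket and on many other symmetric self-similar sets \cite{FS,BK}, and Teplyaev \cite{Tep} proved that on the infinite gasket they are complete (see also \cite{Sab}). For a uniformly elliptic operator $L=-\dv(A\nabla)$ on $\R^n$ they are excluded by unique continuation if $A$ is locally Lipschitz \cite{GL}, or if $n=2$ and $A$ is real and merely measurable \cite{Ale}. When $n\geq3$ and $A$ is only H\"older continuous, unique continuation can fail. This was discovered by Pli\'s \cite{Pli}, and for equations in divergence form by Miller \cite{Mil}; see also Mandache \cite{Man}. Filonov \cite{Fil} then found such an operator with a compactly supported eigenfunction, an example which plays an important role in the theory of periodic operators \cite{Kuc}.

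It is natural to ask how much of the spectral theory of $L$ can be carried by eigenfunctions of this kind, and in particular whether Teplyaev's theorem has a Euclidean counterpart. We have not found the question stated in print, and the earlier constructions known to us do not decide it. Rescaled copies of Filonov's example give infinitely many compactly supported eigenfunctions, but their supports are disjoint. Anderson localization for acoustic operators \cite{FK} gives exponentially decaying eigenfunctions near the edges of spectral gaps. The recent examples of pure point spectrum in \cite{BY} are Schr\"odinger operators, to which unique continuation applies.

Here we show that the answer is as strong as it could be. For each $n\geq3$ there is a uniformly elliptic $A$, locally of class $C^\alpha$ for all $\alpha<1$, such that $L$ has spectrum $[0,\infty)$ and \emph{the compactly supported eigenfunctions of $L$ contain an orthonormal basis of $L^2(\R^n)$} (Theorem~\ref{main}). By the results quoted above, neither the dimension nor the H\"older exponent can be improved.

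To obtain a basis we must cut off eigenfunctions that are given to us, rather than ones we have designed. Multiplying by a cutoff function destroys the equation, and correcting the coefficients afterwards requires a lower bound for the gradient, which is not available. We instead surround the given eigenfunction by a faint copy of an explicit solution of Pli\'s--Miller type, whose gradient is large enough to absorb its tail (Theorem~\ref{cutoff}). The explicit solution is built in Section~\ref{sec:cascade}. That section follows the method of \cite{Pli,Mil,Man}, and the idea of wrapping such a solution around a torus is taken from \cite{Fil}; we give a proof because we need a particular form of the result. The material on spectral gaps in Section~\ref{sec:gap} is also of a standard kind.

\subsection*{Setting}

Fix $n\geq3$ and put $d=n-1$. Functions are real-valued, $\|\cdot\|$ is the $L^2$ norm, and $B_r$ is the open ball of radius $r$ about the origin. A \emph{coefficient} is a measurable symmetric matrix field $A$ with $\Lambda^{-1}I\leq A\leq\Lambda I$. Here $\Lambda$ is fixed and is at least a constant $\Lambda_n$ that will be specified in Section~\ref{sec:cutoff}. We call $A$ \emph{admissible} if it is locally $C^\alpha$ for every $\alpha<1$ and is smooth off a locally finite union of compact smooth hypersurfaces.

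The operator $L_A$ is the self-adjoint operator on $L^2(\R^n)$ associated with the form $q(u,v)=\int A\nabla u\cdot\nabla v$ on $H^1$. The Dirichlet operator on a domain $\Omega$ is $L_{A,\Omega}$. For either operator the norms of $H^{1}_0$ and $H^{-1}$ are equivalent to $\|(L+1)^{\pm1/2}\cdot\|$. Consequently, if $\lambda$ lies in a fixed bounded set and $u\in H^1_0$ lies in a reducing subspace on which the spectrum is at distance at least $\delta$ from $\lambda$, then
\begin{equation}\label{resolvent}
 \|u\|_{H^1}\leq C(1+\delta^{-1})\,\|(L-\lambda)u\|_{H^{-1}}.
\end{equation}

We use analytic perturbation theory for forms \cite[Ch.~VII, \S4]{Kat}. If $P$ is a bounded symmetric matrix field, then an isolated eigenvalue of $L_A$ of finite multiplicity splits into analytic branches for $L_{A+sP}$, and the total eigenprojection is continuous in $s$. The slopes of the branches at $s=0$ are the eigenvalues of the form $\int P\nabla\phi\cdot\nabla\psi$ on the eigenspace. A simple isolated eigenvalue and its eigenfunction depend analytically on any finite number of such parameters. These statements remain true on a common reducing subspace.

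\subsection*{Localized eigenfunctions}

An eigenfunction of $L_A$ with support in $B_\rho$ is still an eigenfunction after any change of $A$ outside $B_\rho$. This allows us to build the operator from the inside out.

\begin{definition}
A \emph{configuration} is a triple $(A,\rho,\K)$ in which $A$ is admissible and $\K$ is a finite dimensional space spanned by eigenfunctions of $L_A$ with support in $B_\rho$. A configuration $(A',\rho',\K')$ \emph{extends} it if $\rho'\geq\rho$, $A'=A$ on $B_\rho$ and $\K'\supset\K$.
\end{definition}

The space $\K^\perp$ reduces every operator whose coefficient agrees with $A$ on $B_\rho$. A superscript $\perp$ on such an operator denotes its restriction to $\K^\perp$.

Many estimates will involve a large radius $R$. A quantity is \emph{exponentially small} if it is $O(e^{-\gamma R})$ for some $\gamma>0$, where $\gamma$ and the implied constant do not depend on $R$ or on the parameters we vary. Throughout, $N=n+2$.

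\section{A periodic medium with a spectral gap}\label{sec:gap}

Thin walls of low conductivity are known to open gaps in the spectrum of a periodic operator; for results of this type see \cite{FKu,HL}. We need to know in addition how many eigenvalues a local perturbation can place in the gap. For $a>0$ let $\Gamma_a=(a,16a)$.

\begin{lemma}\label{count}
There is $\theta=\theta(n)>0$ such that for each $a>0$ there is a smooth periodic field $G_a$, with $\theta^2I\leq G_a\leq I$, for which $\spec(L_{G_a})\cap\Gamma_a=\emptyset$. If a coefficient $A$ equals $G_a$ outside $B_r$, then the spectral subspace of $L_A$ for $\Gamma_a$ has dimension at most $C(1+r)^n$, where $C=C(n,a,\Lambda)$.
\end{lemma}

\begin{proof}
Let $0<\theta\leq\frac14$ and $Q=[0,1]^n$, and call $Q'=[\theta,1-\theta]^n$ the core of $Q$. Take a smooth $\mathbb{Z}^n$-periodic function $\sigma$ with $\theta^2\leq\sigma\leq1$, equal to $1$ on $Q'$ and to $\theta^2$ within distance $\theta/2$ of $\partial Q$. The function $b=\min\{1,2\theta^{-1}\dist(\cdot,\partial Q)\}$ satisfies
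\[
 \int_Q\sigma|\nabla b|^2\leq 4n\theta\leq C_1\theta\int_Qb^2 .
\]
If $w$ has mean zero on $Q'$, we compare $w$ with its composition with the homothety $Q\to Q'$, which moves points by $O(\theta)$. With the Poincar\'e inequality on $Q'$ this gives
\[
 \int_Qw^2\leq C\int_{Q'}|\nabla w|^2+C\theta^2\int_Q|\nabla w|^2\leq C_2\int_Q\sigma|\nabla w|^2 .
\]
The constants $C_1,C_2$ depend only on $n$. Fix $\theta$ with $16C_1C_2\theta\leq1$, define $h$ by $C_1\theta h^{-2}=a$, and put $G_a=\sigma(x/h)I$.

Call a cube of the lattice $h\mathbb{Z}^n$ exterior if it does not meet $B_r$. Let $V\subset H^1$ be the closed span of the copies of $b$ on exterior cubes. Divide the other cubes into $m\leq C(1+r)^n$ subcubes, so small that $\int A\nabla w\cdot\nabla w\geq16a\int w^2$ on each of them when $w$ has mean zero there. Let $W\subset H^1$ consist of the functions with mean zero on each of these subcubes and on the core of each exterior cube. Then $V+W$ has codimension at most $m$, and
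\[
 q(v,v)\leq a\|v\|^2\quad(v\in V),\qquad q(w,w)\geq16a\|w\|^2\quad(w\in W).
\]
In particular $V\cap W=\{0\}$.

Write $\Gamma_a=(\mu-\delta,\mu+\delta)$. If the spectral subspace had dimension greater than $m$, it would contain a nonzero $\psi=v+w\in V+W$. Then
\[
 \langle(L_A-\mu)\psi,w-v\rangle\geq\delta\bigl(\|v\|^2+\|w\|^2\bigr)\geq\delta\|\psi\|\,\|w-v\|,
\]
which contradicts $\|(L_A-\mu)\psi\|<\delta\|\psi\|$. For $A=G_a$ we may treat every cube as exterior, so that $m=0$.
\end{proof}

We say that a configuration $(A,\rho,\K)$ \emph{has exterior $G_a$} if $A=G_a$ outside $B_\rho$. The next estimate is the usual one of Combes and Thomas \cite{CT}.

\begin{lemma}\label{decay}
Let $\lambda$ lie in a compact subset of $\Gamma_a$, and let $-\dv(G_a\nabla\psi)=\lambda\psi$ on $\{R/4<|x|<R\}$, with $H^1$ norm at most $1$ there. Then the $H^1$ norm of $\psi$ on $\{R/2<|x|<R/2+1\}$ is exponentially small.
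\end{lemma}

\begin{proof}
The operator $T=L_{G_a}-\lambda:H^1\to H^{-1}$ has a uniformly bounded inverse. Let $\omega=\gamma\min\{|x|-R/4,\,R-|x|\}_+$. Then $e^\omega Te^{-\omega}-T$ has norm $O(\gamma)$, so for a small fixed $\gamma$ the conjugated operator also has a uniformly bounded inverse. Let $\chi$ be a cutoff supported in the annulus and equal to $1$ at distance more than $1$ from its boundary. Then $T(\chi\psi)$ is bounded in $H^{-1}$ and is supported where $\omega\leq\gamma$. Hence $e^\omega\chi\psi$ is bounded in $H^1$, while $\omega\geq\gamma R/4$ on the stated shell.
\end{proof}

An eigenvalue in the gap therefore survives any remote change in the medium, provided that the remote part does not resonate with it.

\begin{lemma}\label{decouple}
Let $(A,\rho,\K)$ have exterior $G_a$, and let $\mu\in\Gamma_a$ be a simple eigenvalue of $L_A^\perp$ with normalized eigenfunction $\phi$. Let $\Omega$ be $\R^n$ or a bounded domain containing $B_R$. Let $A',A''$ be coefficients on $\Omega$, equal to $G_a$ near infinity if $\Omega=\R^n$. Suppose that $A'=A$ on $B_R$, that $|A'-A''|$ is exponentially small outside $B_{R/2}$, and that
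\[
 \dist\bigl(\mu,\spec(L_{A'',\Omega})\bigr)\geq2R^{-N}.
\]
Then for large $R$ the spectrum of $L_{A',\Omega}^\perp$ in $[\mu-R^{-N},\mu+R^{-N}]$ consists of one simple eigenvalue $\mu'$. Its normalized eigenfunction $\phi'$, with the right sign and extended by zero, is such that
\[
 |\mu'-\mu|,\qquad\|\phi'-\phi\|_{H^1},\qquad\|\phi'\|_{H^1(|x|>R/2)}
\]
are exponentially small. The bounds are uniform as long as $\mu$ stays away from $\partial\Gamma_a$ and from the rest of the spectrum of $L_A^\perp$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff equal to $1$ on $B_{R/2}$ and to $0$ outside $B_{R/2+1}$. Lemma~\ref{decay}, applied with the radii $R,R+2,\dots$, shows that $\phi$ is exponentially small in $H^1(|x|>R/2)$. Thus $\chi\phi\in\K^\perp$ has norm close to $1$, and $(L_{A',\Omega}-\mu)(\chi\phi)$ is exponentially small in $H^{-1}$. By \eqref{resolvent}, $L^\perp_{A',\Omega}$ has spectrum exponentially close to $\mu$. Its spectrum in $\Gamma_a$ is discrete, by Lemma~\ref{count} if $\Omega=\R^n$.

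Now let $\psi\in\K^\perp$ be any normalized eigenfunction of $L_{A',\Omega}$ with eigenvalue $\lambda$ in the stated interval. By Lemma~\ref{decay} and the hypotheses on $A'$ and $A''$, both
\[
 (L_A-\lambda)(\chi\psi)\qquad\text{and}\qquad(L_{A'',\Omega}-\lambda)\bigl((1-\chi)\psi\bigr)
\]
are exponentially small in $H^{-1}$. Apply \eqref{resolvent} to the second, with $\delta=R^{-N}$, to see that $(1-\chi)\psi$ is exponentially small in $H^1$. Apply it to the first, on the orthogonal complement of $\phi$ in $\K^\perp$, to see that $\chi\psi$ is exponentially close in $H^1$ to a multiple of $\phi$. So $\psi$ is exponentially close to $\pm\phi$. Two orthogonal eigenfunctions cannot both have this property.
\end{proof}

\section{A solution from a cascade of modes}\label{sec:cascade}

In this section the variables are $(t,Y)\in\R\times\R^d$, and all functions are $2\pi$-periodic in each $Y_i$. The coordinate vectors are $e_0,e_1,\dots,e_d$, with $e_0$ in the $t$ direction.

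It is convenient to choose a function and its flux first, and to find the coefficient afterwards. For vectors $\xi\neq0$ and $e$, the symmetric matrix
\begin{equation}\label{matrix}
 S(\xi,e)=\frac{e\otimes\xi+\xi\otimes e}{|\xi|^2}-\frac{(e\cdot\xi)\,\xi\otimes\xi}{|\xi|^4}
\end{equation}
satisfies $S(\xi,e)\xi=e$ and $|S(\xi,e)|\leq3|e|/|\xi|$. Thus if $\dv J=-\zeta v$, and $J-Z\nabla v$ is small compared with $\nabla v$, then $v$ solves $-\dv(Z'\nabla v)=\zeta v$ for the nearby matrix $Z'=Z+S(\nabla v,J-Z\nabla v)$.

\begin{proposition}\label{cascade}
There are an integer $k\geq5$ and constants $t_*,\Lambda_*$ with the following property. For each $\zeta\in[1,16]$ there are a symmetric matrix field $Z=Z_\zeta$ and a smooth function $\Psi$ with $-\dv(Z\nabla\Psi)=\zeta\Psi$, such that
\begin{enumerate}
\item $\Lambda_*^{-1}I\leq Z\leq\Lambda_*I$, and $Z=I$ for $t\leq0$ and for $t\geq t_*$;
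\item $Z$ is $C^\alpha$ for all $\alpha<1$, and is smooth except at one value of $t$;
\item $\Psi=e^{\kappa t}\cos kY_1$ for $t\leq0$, where $\kappa=\sqrt{k^2-\zeta}$;
\item $\Psi=0$ for $t\geq t_*$, and $|\Psi|\leq\Lambda_*$ everywhere.
\end{enumerate}
\end{proposition}

The solution will be handed back and forth between modes oscillating in $Y_1$ and in $Y_2$. Each new mode has a higher frequency than the old one, but is arranged to decay more slowly, so that it takes over. The frequency reaches infinity at a finite value of $t$.

\begin{proof}
To a mode $f(t)\cos\nu Y_i$, with any smooth profile $f$, we attach the flux
\begin{equation}\label{flux}
 J=f'\cos(\nu Y_i)\,e_0-\nu^{-1}(f''+\zeta f)\sin(\nu Y_i)\,e_i .
\end{equation}
Its divergence is $-\zeta$ times the mode. Where $f>0$, the flux is $Z$ times the gradient of the mode for any diagonal $Z$ with
\begin{equation}\label{entry}
 Z_{00}=1,\qquad Z_{ii}=\nu^{-2}(f''/f+\zeta).
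\end{equation}
Our $\Psi$ will be a sum of modes, and its flux the corresponding sum of the fields \eqref{flux}.

Put
\[
 k_j=\lfloor j^2\log^3j\rfloor,\qquad \ell_j=\frac{2\log k_j}{k_j-k_{j-1}}.
\]
Then $\ell_j\asymp(j\log^2j)^{-1}$ is summable, $\ell_jk_j\asymp j\log j$, and $k_{j\pm1}/k_j=1+O(1/j)$. Let $j_0$ be a large absolute constant and $k=k_{j_0}$.

On $0\leq t\leq8k$ take $\Psi=f(t)\cos kY_1$ with $f(0)=1$. Here $w=f'/f$ decreases smoothly from $\kappa$ to $-k$, is constant near both ends, and has $|w'|\leq\frac12$. By \eqref{entry} we need $Z_{11}=k^{-2}(w^2+w'+\zeta)$, which lies in $[\frac12k^{-2},2]$ and equals $1$ near $t=0$. Let the other diagonal entries be $1$.

Stages $j=j_0,j_0+1,\dots$ now follow one another. Stage $j$ has length $6\ell_j$ and midpoint $m_j$, and we write $s=(t-m_j)/\ell_j\in[-3,3]$. At its start
\[
 \Psi=f(t)\cos k_jY_i,\qquad f(t)=c_je^{-k_j(t-m_j)},
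\]
with $c_j>0$ and $i\in\{1,2\}$. The matrix there is constant and diagonal, with $Z_{ii}=1+\zeta k_j^{-2}$ and $Z=I+O(1/j)$. Let $\{i,i'\}=\{1,2\}$, and consider the second mode
\[
 g(t)\cos k_{j+1}Y_{i'},\qquad g(t)=c_je^{-k_{j-1}(t-m_j)},\qquad\text{for which}\quad g/f=k_j^{2s}.
\]
We make five moves. Each transition uses a fixed smooth function of $s$ that is constant near the ends of its interval.
\begin{itemize}
\item On $[-3,-2]$, move $Z_{i'i'}$ to $k_{j+1}^{-2}(k_{j-1}^2+\zeta)$. This does not affect the first mode, and now both modes are solutions for the diagonal matrix $Z^0$ so obtained.
\item On $[-2,-1]$, add the second mode with profile $\chi g$, where $\chi$ rises from $0$ to $1$.
\item On $[-1,1]$, keep both modes and the matrix $Z^0$.
\item On $[1,2]$, replace $f$ by $\chi f$, where $\chi$ falls from $1$ to $0$.
\item On $[2,3]$, continue $g$ so that $-g'/g$ rises from $k_{j-1}$ to $k_{j+1}$, and define $Z_{i'i'}$ by \eqref{entry}.
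\end{itemize}
At the end we have the initial state for stage $j+1$, with $i'$ in place of $i$.

It remains to define $Z$ in the second and fourth moves. In the second,
\[
 e=J-Z^0\nabla\Psi=-k_{j+1}^{-1}(\chi''g+2\chi'g')\sin(k_{j+1}Y_{i'})\,e_{i'}=O(k_jg).
\]
The gradient of the first mode has length exactly $k_jf$, and $g\leq k_j^{-2}f$, so $|\nabla\Psi|\geq\frac12k_jf$. Each differentiation costs a factor $O(k_j)$. Hence $Z=Z^0+S(\nabla\Psi,e)$ differs from $Z^0$ by $O(k_j^{-2})$, has gradient $O(k_j^{-1})$, and equals $Z^0$ near the ends of the interval. The fourth move is the same with the roles reversed, since there $f\leq k_j^{-2}g$ and the second mode has gradient of length at least $k_{j-1}g$.

In the first and fifth moves $|\nabla Z|=O(1/(j\ell_j))$. Thus throughout stage $j$
\begin{equation}\label{stagebounds}
 |Z-I|\leq C/j,\qquad|\nabla Z|\leq C\log^2j,
\end{equation}
and $Z$ is uniformly elliptic if $j_0$ is large. The stages accumulate at a finite $t_*$, and we put $Z=I$, $\Psi=0$ for $t\geq t_*$.

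Take two points at small distance $r$, the earlier one in stage $j$. If the later one is beyond stage $j+1$ then $r\geq6\ell_{j+1}$. So in all cases \eqref{stagebounds} shows that the values of $Z$ at these points differ by at most
\[
 C\min\{1/j,\;r\log^2j\}\leq Cr\log^2(1/r).
\]
This proves (2).

Finally, the larger of the two amplitudes decreases during stage $j$ by a factor at most $e^{-6\ell_jk_{j-1}}\leq e^{-j}$. Since $k_j$ grows polynomially, $\Psi$ and its flux tend to zero with all derivatives as $t\to t_*$. The equation therefore holds everywhere, and $\Psi$ is bounded as claimed.
\end{proof}

\section{Cutting off an eigenfunction}\label{sec:cutoff}

We begin by placing the cylinder of Section~\ref{sec:cascade} around a large ball. The torus $\T^d=(\R/2\pi\mathbb{Z})^d$ embeds in $\R^{d+1}$, as one sees by induction, rotating a torus that lies in a half-space. A thin collar of this hypersurface has coordinates $(t,y)$, and replacing $t$ by the integral in $t$ of the Jacobian makes the Jacobian constant. After shrinking the collar, translating and rescaling, we obtain a smooth embedding with constant Jacobian
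\[
 \Theta:[-3,3]\times\T^d\to\R^n\setminus\overline{B_1}.
\]
We may assume that $\Theta(\{0\}\times\T^d)$ bounds a bounded domain which contains $B_1$ and the half $t<0$ of the collar.

Given $a>0$ and a large integer $M$, put $R=M/\sqrt a$ and use the coordinates
\[
 x=R\,\Theta(t/M,Y/M),\qquad|t|\leq3M,\quad Y\in(\R/2\pi M\mathbb{Z})^d.
\]
This collar lies in $B_{CR}\setminus B_R$. The derivative of the coordinate map is $a^{-1/2}D\Theta$ and its Jacobian is constant. Hence, with $Z^\sharp=D\Theta\,Z\,D\Theta^T$,
\begin{equation}\label{transfer}
 -\dv_{t,Y}(Z\nabla v)=\zeta v\quad\Longleftrightarrow\quad-\dv_x(Z^\sharp\nabla v)=a\zeta v .
\end{equation}

We can now specify $\Lambda_n$. We take it so large that $I$, $I^\sharp$, and all the fields $G_a$ and $Z_\zeta^\sharp$ lie between $2\Lambda_n^{-1}I$ and $\frac12\Lambda_nI$. This leaves room for small perturbations of them.

For a coefficient $A$ we write $A[Z]=\omega Z^\sharp+(1-\omega)A$. Here $\omega$ is a fixed smooth function of $t/M$ with values in $[0,1]$, equal to $1$ for $|t|\leq2M$, and equal to $0$ near the ends of the collar and off it. The bounded domain enclosed by the torus $t=0$ is denoted $D$.

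\begin{theorem}\label{cutoff}
Let $(A,\rho,\K)$ have exterior $G_a$. Let $\lambda_1,\dots,\lambda_m\in\Gamma_a$ be distinct simple eigenvalues of $L_A^\perp$, with normalized eigenfunctions $\phi_1,\dots,\phi_m$. Suppose that there is a shell $O=\{r<|x|<r+1\}$, with $r\geq\rho$, on which no $\phi_l$ vanishes identically.

Then for any $\epsilon>0$ there is an extension $(A',\rho',\K\oplus\R v)$ with exterior $G_a$ such that $\|v-\phi_1\|<\epsilon$. Moreover, the restriction of $L_{A'}$ to $(\K\oplus\R v)^\perp$ has $m-1$ distinct simple eigenvalues in $\Gamma_a$ whose normalized eigenfunctions $\phi_2',\dots,\phi_m'$ satisfy $\|\phi_l'-\phi_l\|<\epsilon$.
\end{theorem}

The new eigenfunction will be approximately $\phi_1+R^{-n}\Psi$, with $\Psi$ living on the collar. The second term is negligible in $L^2$. Near $t=0$, however, it is far larger than the exponentially small tail of the first, and that is where we remove the tail.

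The difficulty is that the collar may bring of the order of $R^n$ new eigenvalues into the gap, and any of them might resonate with one of the $\lambda_l$. We therefore need two parameters. One holds $\lambda_1$ at the energy to which the collar is tuned, and the other moves the remaining eigenvalues out of the way. They are supplied by the following lemma.

\begin{lemma}\label{parameters}
There are smooth symmetric matrix fields $P,P'$, compactly supported in $O$, such that the functionals $\mathcal{E}_l(P)=\int P\nabla\phi_l\cdot\nabla\phi_l$ satisfy
\[
 \mathcal{E}_1(P)=0,\qquad\mathcal{E}_1(P')=1,\qquad\mathcal{E}_l(P)\neq0\quad(2\leq l\leq m).
\]
\end{lemma}

\begin{proof}
The $\phi_l$ are smooth on $O$. Since $\lambda_l\neq0$ and $\phi_l\not\equiv0$ on $O$, the gradient $\nabla\phi_l$ is nonzero on some ball in $O$. In particular $\mathcal{E}_1\neq0$.

Suppose that $\mathcal{E}_l=c\,\mathcal{E}_1$ for some $l\geq2$. Then $\nabla\phi_l\otimes\nabla\phi_l=c\,\nabla\phi_1\otimes\nabla\phi_1$ on $O$. On a ball where $\nabla\phi_l\neq0$ this gives $\nabla\phi_l=c'\nabla\phi_1$ with $c'$ constant. Applying $-\dv(G_a\,\cdot\,)$ gives $\lambda_l\phi_l=c'\lambda_1\phi_1$, and then $\lambda_l\nabla\phi_l=\lambda_1\nabla\phi_l$, a contradiction.

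So no $\mathcal{E}_l$ with $l\geq2$ vanishes identically on the kernel of $\mathcal{E}_1$. That kernel is not a finite union of proper subspaces, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cutoff}]
For small $p=(s,s')$ let $A_p=A+sP+s'P'$. Let $\lambda_l(p)$ and $\phi_l(p)$ be the corresponding simple eigenvalues and normalized eigenfunctions on $\K^\perp$. Each $(A_p,r+1,\K)$ is a configuration with exterior $G_a$, and Lemma~\ref{decouple} applies to these uniformly in $p$. In what follows $M$, and so $R$, tends to infinity.

\smallskip
\emph{Step 1: avoiding resonances.} The Dirichlet operator $L_{A[I],D}$ has $O(R^n)$ eigenvalues in $\Gamma_a$, by ellipticity and because $D\subset B_{CR}$. The set of points of $\Gamma_a$ within $3R^{-N}$ of its spectrum thus has measure $O(R^{-2})$. Choose $z\in[\lambda_1,\lambda_1+R^{-1}]$ outside this set. Let $\zeta=z/a$, and take $Z$ and $\Psi$ from Proposition~\ref{cascade}. By Lemma~\ref{count}, the operator $L_{A[Z]}$ also has only $O(R^n)$ points of spectrum in $\Gamma_a$.

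By Lemma~\ref{parameters} and the implicit function theorem, the equation $\lambda_1(s,s')=z$ has a smooth solution $s'=\vartheta(s,z)$ for $(s,z)$ near $(0,\lambda_1)$, with $\vartheta=\partial_s\vartheta=0$ at that point. For $l\geq2$ the $s$ derivative of $\lambda_l(s,\vartheta(s,z))$ at that point is $\mathcal{E}_l(P)\neq0$, so it is bounded away from zero nearby. We may therefore choose $s\in[0,R^{-1}]$ so that each $\lambda_l(s,\vartheta(s,z))$, $l\geq2$, is at distance at least $3R^{-N}$ from $\spec(L_{A[Z]})$.

We keep one small adjustment in reserve, and put
\[
 p=\bigl(s,\vartheta(s,z)+\tau\bigr),\qquad|\tau|\leq R^{-N-1}.
\]
Then $p=O(R^{-1})$ and $\lambda_1(p)-z=\tau(1+o(1))$. For all such $\tau$,
\begin{align}
 \dist\bigl(\lambda_1(p),\spec(L_{A[I],D})\bigr)&\geq2R^{-N},\label{nonresone}\\
 \dist\bigl(\lambda_l(p),\spec(L_{A[Z]})\bigr)&\geq2R^{-N}\qquad(l\geq2).\label{nonrestwo}
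\end{align}

\smallskip
\emph{Step 2: an exact solution in $D$.} Write $L_\tau=L_{A_p[I],D}$. By \eqref{nonresone} we may apply Lemma~\ref{decouple} to $A_p$, with $\Omega=D$, $A'=A_p[I]$ and $A''=A[I]$. We obtain a simple eigenvalue $\mu_\tau$ of $L_\tau^\perp$ with normalized eigenfunction $\phi^\tau$. They are exponentially close to $\lambda_1(p)$ and $\phi_1(p)$, and they depend continuously on $\tau$. The rest of the spectrum of $L^\perp_\tau$ is at distance at least $\frac12R^{-N}$ from $z$.

Let $\chi_1(t)$ be a smooth step from $0$ on $t\leq-M-1$ to $1$ on $t\geq-M$, and extend $\chi_1\Psi$ by zero to the rest of $D$. By \eqref{transfer} and property (3) of $\Psi$, the function
\[
 F=-\dv\bigl(A_p[I]\nabla(\chi_1\Psi)\bigr)-z\chi_1\Psi
\]
is supported in $-M-1\leq t\leq-M$. It is exponentially small in $L^2$, orthogonal to $\K$, and independent of $\tau$.

Put $\eta=R^{-n}$. The left side of
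\begin{equation}\label{solvability}
 \mu_\tau-z+\eta\langle F,\phi^\tau\rangle=0
\end{equation}
is continuous in $\tau$, and equals $\tau(1+o(1))$ up to an exponentially small error. It therefore changes sign on $|\tau|\leq R^{-N-1}$, and we fix $\tau$ so that \eqref{solvability} holds.

Let $w\in H_0^1(D)$ be the solution, orthogonal to $\K$ and to $\phi^\tau$, of
\[
 (L_\tau-z)w=-F+\langle F,\phi^\tau\rangle\phi^\tau .
\]
By \eqref{resolvent} it is exponentially small in $H^1$. It follows from \eqref{solvability} that
\[
 u=\phi^\tau+\eta(\chi_1\Psi+w)
\]
solves $-\dv(A_p[I]\nabla u)=zu$ in $D$.

\smallskip
\emph{Step 3: absorbing the tail.} We work in the coordinates $(t,Y)$. On $-4<t<0$ we have $u=\eta\Psi+\psi$, where $\psi=\phi^\tau+\eta w$ solves $-\Delta\psi=\zeta\psi$ and is exponentially small in $L^2$. By interior estimates, $\psi$ is exponentially small in $C^2$ on the slab $-3\leq t\leq-1$.

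Let $\chi_2(t)$ fall smoothly from $1$ to $0$ strictly inside this slab, and take $\beta\in C_c^\infty(-3,-1)$ with $\int\beta=1$. Define
\begin{gather*}
 c(Y)=-\zeta^{-1}\int\chi_2'\,\partial_t\psi\,dt,\qquad
 X(t,Y)=-\int_{-3}^t\bigl(\chi_2'\,\partial_t\psi+\zeta\beta c\bigr)\,dt',\\
 v=\eta\Psi+\chi_2\psi+\beta c,\qquad
 J=\eta\nabla\Psi+\chi_2\nabla\psi+Xe_0 .
\end{gather*}
The choice of $c$ makes $X$ vanish near both ends of the slab, and
\[
 \dv J+\zeta v=\chi_2'\,\partial_t\psi+\zeta\beta c+\partial_tX=0 .
\]
We have $J=\nabla v$ near both ends, with $v=u$ near $t=-3$ and $v=\eta\Psi$ near $t=-1$.

On the slab $|\nabla\Psi|\geq\kappa e^{-3\kappa}$, while $\nabla v-\eta\nabla\Psi$ and $J-\nabla v$ are exponentially small. Since $\eta=R^{-n}$, the matrix $S(\nabla v,J-\nabla v)$ of \eqref{matrix} is smooth, exponentially small, and supported in the interior of the slab. Put
\[
 Z'=Z+S(\nabla v,J-\nabla v),\qquad A'=A_p[Z'].
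\]
Extend $v$ to be $u$ inside the torus $t=-3$, to be $\eta\Psi$ for $-1\leq t\leq t_*$, and to be zero outside the torus $t=t_*$.

Then $A'$ is admissible, equals $A$ on $B_\rho$, and equals $G_a$ outside some ball $B_{\rho'}$ containing the collar. The function $v$ is a compactly supported eigenfunction of $L_{A'}$ with eigenvalue $z$. It is orthogonal to $\K$, because it agrees with $\phi^\tau+\eta w$ on $B_\rho$. Finally $\eta\|\chi_1\Psi\|=O(R^{-n+d/2})$ and $\phi^\tau\to\phi_1$, so $v\to\phi_1$ in $L^2$.

\smallskip
\emph{Step 4: the other eigenfunctions.} We have $A'=A_p$ on $B_R$, and $A'-A[Z]$ is exponentially small outside $B_{R/2}$. By \eqref{nonrestwo}, Lemma~\ref{decouple} applies to $A_p$ and $\lambda_l(p)$ for each $l\geq2$, with $\Omega=\R^n$ and $A''=A[Z]$. It gives a simple eigenvalue of $L_{A'}^\perp$ that tends to $\lambda_l$, with eigenfunction $\phi_l'\to\phi_l$. For large $R$ these eigenvalues differ from each other and from $z$, so the $\phi_l'$ are orthogonal to $v$. This completes the proof.
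\end{proof}

\section{A basis of localized eigenfunctions}

Repeated use of Theorem~\ref{cutoff} lets us cut off any finite collection of eigenfunctions in the gap.

\begin{proposition}\label{window}
Let $(A,\rho,\K)$ have exterior $G_a$, and let $E$ be the sum of the eigenspaces of $L_A^\perp$ for some set of eigenvalues in $\Gamma_a$. For any $\epsilon>0$ there is an extension $(A',\rho',\K')$ such that every unit vector of $E$ is within $\epsilon$ of $\K'$.
\end{proposition}

\begin{proof}
The space $E$ is finite dimensional by Lemma~\ref{count}. Suppose $E\neq\{0\}$. We will produce an extension $(\tilde A,\tilde\rho,\tilde\K)$ with exterior $G_a$, and a space $\tilde E$ of the same kind for it, so that unit vectors of $E$ are as close as we please to $\tilde\K\oplus\tilde E$. Either $\dim\tilde E<\dim E$, or the dimensions agree and $\tilde E$ involves more distinct eigenvalues than $E$. After at most $(\dim E)^2$ such steps the space is zero, and the proposition follows.

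If $E$ contains a nonzero function with compact support, then the components of this function in the eigenspaces also have compact support, being obtained from it by applying polynomials in $L_A$. In this case we move one such eigenfunction from $E$ to $\K$ and increase $\rho$.

Otherwise, choose $r\geq\rho$ so large that no nonzero element of $E$ vanishes on $B_r$, and let $O=\{r<|x|<r+1\}$. No eigenfunction $\phi\in E$ vanishes identically on $O$. If one did, its part outside $B_r$ would lie in $\K^\perp$ and satisfy the same eigenvalue equation, so it would belong to $E$. As it vanishes on $B_r$ it would be zero, and $\phi$ would have compact support.

If all the eigenvalues in question are simple, we apply Theorem~\ref{cutoff} and let $\tilde E$ be the span of $\phi_2',\dots,\phi_m'$.

If one of them is multiple, take orthonormal $\phi,\psi$ in its eigenspace. There is a smooth symmetric $P$, compactly supported in $O$, for which the form $\int P\nabla\cdot\,\nabla\cdot$ is not a multiple of the inner product on this eigenspace. For if not, then on $O$
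\[
 \nabla\phi\otimes\nabla\psi+\nabla\psi\otimes\nabla\phi=0,\qquad\nabla\phi\otimes\nabla\phi=\nabla\psi\otimes\nabla\psi .
\]
This forces $\nabla\phi=0$ on $O$, and then $\phi=0$ there by the eigenvalue equation. So the eigenvalue splits when $A$ is replaced by $\tilde A=A+sP$ with $s\neq0$ small. We take $\tilde\rho=r+1$ and $\tilde\K=\K$, and let $\tilde E$ be the sum of the perturbed eigenspaces.
\end{proof}

The gap $\Gamma_a$ may be placed at any energy without changing the ellipticity constant. We can therefore exhaust the spectral measure of a function one interval at a time.

\begin{theorem}\label{main}
Let $n\geq3$ and $\Lambda\geq\Lambda_n$. Let $A_0$ be a smooth symmetric matrix field on $\R^n$ with $\Lambda^{-1}I\leq A_0\leq\Lambda I$, and let $\rho_0>0$. There is a symmetric matrix field $A$ with the same bounds such that
\begin{enumerate}
\item $A=A_0$ on $B_{\rho_0}$;
\item $A$ is locally $C^\alpha$ for every $\alpha<1$, and is smooth off a locally finite union of embedded tori;
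\item $L^2(\R^n)$ has an orthonormal basis consisting of compactly supported eigenfunctions of $-\dv(A\nabla)$;
\item the spectrum of $-\dv(A\nabla)$ is $[0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We claim that, given $f\in C_c^\infty$ and $\delta>0$, every configuration has an extension $(A',\rho',\K')$ with $\dist(f,\K')^2\leq2\delta$.

For any coefficient $A$, the spectral measure $\nu_f$ of $f$ satisfies
\[
 \int\lambda\,d\nu_f\leq\Lambda\|\nabla f\|^2,\qquad
 \int\lambda^{-1}\,d\nu_f\leq\Lambda\|(-\Delta)^{-1/2}f\|^2 .
\]
The last quantity is finite because $n\geq3$. Hence there is a finite collection of intervals $(2a,8a)$, say $m$ of them, whose union carries all but $\delta$ of $\nu_f$. The collection depends on $f$, $\delta$ and $\Lambda$ but not on $A$.

Let $(A,\rho,\K)$ be a configuration, and let $g$ be the component of $f$ in $\K^\perp$. Since $\K$ reduces $L_A$ we have $\nu_g\leq\nu_f$. If $\|g\|^2>2\delta$, then one of our intervals $U=(2a,8a)$ has $\nu_g(U)>\delta/m$.

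For $r\geq\rho$, let $A_r$ be $A$ on $B_r$ and $G_a$ outside $B_{r+1}$, joined by a smooth convex combination. The energy estimate gives
\[
 \bigl\|(L_{A_r}+1)^{-1}\varphi-(L_A+1)^{-1}\varphi\bigr\|\leq C\,\|\nabla(L_A+1)^{-1}\varphi\|_{L^2(|x|>r)},
\]
so $L_{A_r}\to L_A$ in the strong resolvent sense. The spectral measures of $g$ therefore converge weakly. As $U$ is open, for large $r$ the projection of $g$ on the spectral subspace $E$ of $L^\perp_{A_r}$ for $U$ has squared norm greater than $\delta/m$.

Apply Proposition~\ref{window} to $(A_r,r+1,\K)$ and $E$, with $\epsilon$ small. We obtain an extension in which the projection of $g$ on $\K'$ has squared norm at least $\delta/2m$. Thus
\[
 \dist(f,\K')^2\leq\dist(f,\K)^2-\delta/2m,
\]
and the claim follows after finitely many repetitions.

Now let $f_1,f_2,\dots\in C_c^\infty$ be dense in $L^2$, with each function listed infinitely often. Starting from $(A_0,\rho_0,\{0\})$, use the claim to form successive extensions $(A_j,\rho_j,\K_j)$ with $\dist(f_j,\K_j)\leq1/j$. We may also arrange that $A_j=I$ on some ball of radius $j$ inside $B_{\rho_j}$, by making this change outside the previous ball and then increasing the radius. In particular $\rho_j\to\infty$.

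Define $A$ to equal $A_j$ on $B_{\rho_j}$. It satisfies (1). It satisfies (2) because the only singularities introduced are the tori $t=t_*$. Each $\K_j$ is spanned by compactly supported eigenfunctions of $L_A$, and $\bigcup_j\K_j$ is dense. Diagonalizing $L_A$ on each $\K_j\ominus\K_{j-1}$ gives (3). Plane waves, cut off to the balls on which $A=I$, form Weyl sequences for every $\lambda\geq0$, which gives (4).
\end{proof}

\begin{corollary}
Let $L$ be the operator of Theorem~\ref{main}. There is a dense subspace of $L^2(\R^n)$ such that each $f$ in it has the following property: one compact set contains the support of $\Phi(L)f$ for every Borel function $\Phi$. In particular it contains the supports of $e^{-tL}f$, $e^{itL}f$, $\cos(t\sqrt L)f$ and $L^tf$ for all $t\geq0$.
\end{corollary}

\begin{proof}
Take the finite linear combinations of the basis elements.
\end{proof}

\begin{remark}
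Since $A$ is uniformly elliptic, the heat kernel of $L$ has two-sided Gaussian bounds \cite{Aro}. Complete localization of this kind is thus compatible with ordinary diffusion, just as it is compatible with sub-Gaussian diffusion on the infinite gasket. Our construction uses anisotropic coefficients, and because it works at arbitrarily small length scales it does not give a bound for the H\"older norms that is uniform over $\R^n$. We do not know whether $A$ can be taken to be scalar, or to be close to $I$ in $C^\alpha(\R^n)$.
\end{remark}

\end{document}
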